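\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bP}{\mathsf{P}}
\newcommand{\bK}{\mathsf{K}}
\newcommand{\bI}{\mathsf{I}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\Pp}{\mathbf{P}^1}
\newcommand{\Pt}{\mathbf{P}^2}
\newcommand{\Mb}{\overline{M}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\PT}{\mathrm{PT}}
\newcommand{\ZGW}{\mathsf{Z}_{\GW}}
\newcommand{\ZPT}{\mathsf{Z}_{\PT}}
\newcommand{\Ah}{\widehat{A}}
\newcommand{\lang}{\left\langle}
\newcommand{\rang}{\right\rangle}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
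\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ev}{ev}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}

\begin{document}

\title{Stable pairs in $K$-theory\\ and\\ Gromov--Witten theory of fivefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $Z$ be a Calabi--Yau fivefold which is the total space of a sum of
two line bundles over a toric threefold $X$. We prove that the
equivariant Gromov--Witten partition function of $Z$ equals the
$K$-theoretic stable pair partition function of $X$ defined by Nekrasov
and Okounkov. The equality holds in all genera and all degrees, and to
all orders in the parameters of the full Calabi--Yau torus. This is the
toric case of the refined GW/PT correspondence conjectured by Brini and
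Schuler. It shows that the refined topological string, and with it the
five dimensional instanton partition function in a general
$\Omega$-background, is a count of stable maps. The main new tool is a
uniqueness argument based on the monodromy of the quantum differential
equation of the conifold.
\end{abstract}

\section{Introduction}

\subsection{}

The question studied here comes from gauge theory. The partition
function of a supersymmetric five dimensional theory on a circle is an
Euler characteristic in the equivariant $K$-theory of instanton moduli
spaces, and it depends on two rotation parameters $q_1,q_2$ \cite{N}.
Carlsson, Nekrasov, and Okounkov \cite{CNO} expressed it through vertex
operators for abelian quiver theories. They proposed such formulas as a
test of the duality between type IIA strings and M-theory.

The M-theory side received a general form in \cite{NO}. One starts with
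a threefold $X$ and two line bundles on it with $L_4\otimes L_5=K_X$,
so that the total space $Z$ of $L_4\oplus L_5$ is a Calabi--Yau
fivefold. The index of membranes in $Z$ is expected to be a generating
function $\ZPT$ of Euler characteristics on the moduli spaces of stable
pairs on $X$. Its box counting variable $q$ is the coordinate on the
group $\C^\times_q$ that scales $L_4$ and $L_5$ with opposite weights.
Instanton sums, and the refined topological vertex of \cite{IKV}, arise
for $Z=X\times\C^2$ with $X$ toric and Calabi--Yau.

\subsection{}

The string side of the duality should be a sum over worldsheets. When
$q_1q_2=1$, it is the Gromov--Witten partition function of $X$, and the
duality becomes the correspondence of \cite{MNOP}. For general
$q_1,q_2$, Brini and Schuler \cite{BS} proposed to use the equivariant
Gromov--Witten partition function $\ZGW$ of the fivefold itself. They
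conjectured that
\begin{equation}\label{intro}
\ZGW(Z)=\ZPT(X,L_4,L_5)\,,
\end{equation}
where the variables on the right are the exponentials of those on the
left. Their conjecture is stated for $Z=X\times\C^2$. For general
$L_4,L_5$, see Giacchetto, Pandharipande, and Schuler
\cite[Conjecture 1.7]{GPS}.

The difficulty is that localization expresses $\ZGW$ through integrals
of five Hodge classes over $\Mb_{g,n}$, whereas the topological vertex
evaluates integrals of three. The conjecture was proven in \cite{BS}
for the resolved conifold with a special torus action, and the same
paper treats local $\Pt$ in the Nekrasov--Shatashvili limit. Schuler
\cite{Sch} developed a vertex formalism for torus actions that have two
opposite weights at every fixed point. Local curves in degree one are
treated in \cite{GPS}. See also \cite{YZ}, and \cite{HS} for
computational evidence, including the comparison with instanton sums.

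\subsection{}

We prove \eqref{intro} for every smooth quasiprojective toric threefold
$X$, Calabi--Yau or not, and for all $L_4,L_5$. No restriction is
placed on the curve class, the genus, or the equivariant parameters.
The precise statement is Theorem \ref{T1} in Section \ref{s_T1}.

Section \ref{s_app} contains applications. These include the rigidity
conjecture of \cite{BS} for toric threefolds with proper moduli of
stable pairs, the Gromov--Witten interpretation of the refined vertex
and of instanton sums, and the equality \eqref{intro} for all local del
Pezzo surfaces.

\subsection{}

The proof does not evaluate quintuple Hodge integrals. In Section
\ref{s_red} we write both sides of \eqref{intro} as Gromov--Witten
series of the \emph{threefold} $X$ with universal descendent
insertions. For the left side this uses the quantum Riemann--Roch
theorem of Coates and Givental \cite{CG}. For the right side it uses
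the descendent correspondence of Pandharipande and Pixton \cite{PP1}.
The insertions are far from explicit, and the task is to show that they
coincide.

Suppose they do not, and let $\delta$ be the leading term of their
difference. We evaluate $\delta$ on the resolved conifold. On both
sides, the free energies of positive genus have algebraic derivatives
in the K\"ahler parameter. Genus zero descendents, however, are
multiple polylogarithms, and we show that they satisfy only the obvious
quadratic relations. This forces $\delta$ to be a combination of the
insertions that appear in Mumford's formula for the Chern character of
the Hodge bundle. That is the content of Section \ref{s_con}. The
remaining coefficients are shown to vanish in Section \ref{s_proof},
using curves of degree one with special weights.

Thus the only $K$-theoretic count that we need in all degrees is that
of the conifold. It is the double infinite product that also normalizes
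the Ext operator in \cite{CNO}.

\subsection{}

Two related questions are not settled here. We prove that each
homogeneous term of $\ZPT$ is a rational function of $q$, which is
what \eqref{intro} requires, but we do not prove that $\ZPT$ is
rational jointly in all variables. We also do not treat fivefolds in
which the fixed locus of $\C^\times_q$ is disconnected.

\section{Background}

\subsection{The fivefold}

Let $X$ be a smooth quasiprojective toric threefold, and let $T$ be a
torus that acts on $X$ through a surjection onto the dense torus. Let
$L_4,L_5$ be $T$-equivariant line bundles with an equivariant
isomorphism $L_4\otimes L_5\cong K_X$. The group $\C^\times_q$ scales
the fibers of $L_4$ and $L_5$ with weights $q$ and $q^{-1}$. The action
of $T\times\C^\times_q$ on the total space $Z$ of $L_4\oplus L_5$
preserves the holomorphic $5$-form.

All characteristic classes are equivariant, and all integrals and Euler
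characteristics are defined by localization \cite{GP}. We write $s$ for
the weight of $\C^\times_q$, so that $q=e^s$, and set
$$
c_i=c_i(TX)\,,\quad l_i=c_1(L_i)\,,\quad l=\tfrac12(l_4-l_5)\,,\quad
d_\beta=(c_1,\beta)\,.
$$
The Chern roots of the normal bundle to $X\subset Z$ are
$$
\epsilon_4=s+l_4=s+l-\tfrac12c_1\,,\qquad
\epsilon_5=-s+l_5=-s-l-\tfrac12c_1\,.
$$

\subsection{Stable maps}

\subsubsection{}

Let $\Mb'_{g,r}$ denote the moduli of stable maps whose domains may be
disconnected but have no contracted connected components. Define
$$
\ZGW=\sum_{\beta,g}Q^\beta\int_{[\Mb'_g(Z,\beta)]^\vir}1\,.
$$
The class $\beta=0$ contributes $1$. No genus counting variable is
needed, since the term of genus $g$ is homogeneous of degree $2g-2$ on
$\Lie(T\times\C^\times_q)$.

We denote the Hodge bundle by $\E$ and put
$\Lambda(x)=\sum_i(-1)^i\lambda_ix^{g-i}$. Mumford's relation
\cite{Mum} is
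\begin{equation}\label{mumrel}
\Lambda(x)\Lambda(-x)=(-x^2)^g\,.
\end{equation}

\subsubsection{}

Let $E_i=R\pi_*f^*L_i$, where $\pi$ is the universal curve and $f$ is
the universal map to $X$. The rank of $E_i$ is $1-g+(l_i,\beta)$.
Localization with respect to $\C^\times_q$ replaces $Z$ by $X$ and
inserts the inverse Euler class of $qE_4+q^{-1}E_5$. Expanding it in
$1/s$, we get
\begin{multline}\label{ZGW}
\ZGW=\sum_{\beta,g}Q^\beta(-1)^{(l_5,\beta)}s^{d_\beta}\hbar^{g-1}\\
\times\int_{[\Mb'_g(X,\beta)]^\vir}\exp\sum_{k\ge1}\frac{(k-1)!}{s^k}
\Big((-1)^k\ch_kE_4+\ch_kE_5\Big)\,,
\end{multline}
where $\hbar=-s^2$.

\subsection{Stable pairs}

\subsubsection{}

Let $P_n(X,\beta)$ be the moduli space of stable pairs $\cO_X\to F$
with $[F]=\beta$ and $\chi(F)=n$, and let $\F$ be the universal sheaf
\cite{PT}. The virtual tangent bundle is
\begin{equation}\label{Tvir}
T^\vir=\chi(F)+\chi(F,\cO_X)-\chi(F,F)\,.
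\end{equation}
Following \cite{NO}, we set
$$
\widetilde\cO_\vir=(-1)^{n+(l_4,\beta)}q^{n-d_\beta/2}\,\cO_\vir\otimes
\Big(K_\vir\otimes\det\chi\big(F\otimes(L_4-L_5)\big)\Big)^{1/2}
$$
and
$$
\ZPT=\sum_{\beta,n}Q^\beta\,
\chi\big(P_n(X,\beta),\widetilde\cO_\vir\big)\,.
$$

\subsubsection{}

The descendents in the theory of stable pairs are the classes
$$
\tau_k(\gamma)=\pi_{*}\big(\ch_{k+2}(\F)\,\gamma\big)\,,\quad k\ge0\,,
\quad\gamma\in H^*_T(X)\,,
$$
where $\pi$ is now the projection along $X$. Since $l_4+l_5+c_1=0$, the
Grothendieck--Riemann--Roch formula gives
$c_1\,\chi(F\otimes(L_4-L_5))=2\tau_1(l)$. We pull functions on $T$
back to $\Lie T$ by the exponential map and expand them at the origin.
The virtual Riemann--Roch theorem \cite{FG}, applied on the fixed loci,
then gives
\begin{equation}\label{ZPT}
\ZPT=\sum_{\beta,n}Q^\beta(-1)^{n+(l_4,\beta)}q^{n-d_\beta/2}
\int_{[P_n(X,\beta)]^\vir}\Ah(T^\vir)\,e^{\tau_1(l)}\,.
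\end{equation}
Here $\Ah$ is the multiplicative class defined by
$\Ah(x)=\frac{x/2}{\sinh(x/2)}$.

\subsubsection{}

Suppose $X$ is the resolved conifold $\cO(-1)\oplus\cO(-1)\to\Pp$ and
$Z=X\times\C^2$. Then, for the full torus,
\begin{equation}\label{conPT}
\ln\ZPT=\sum_{d>0}\frac{Q^d}{d}\,
\frac1{4\sinh(d\epsilon_4/2)\sinh(d\epsilon_5/2)}\,.
\end{equation}
This known formula follows from the rigidity theorem and the refined
vertex limit of \cite{NO}, together with the evaluation of the refined
vertex sum in \cite{IKV}. See also \cite{Arb,KOO}.

\subsection{The correspondence}\label{s_T1}

\subsubsection{}

We assign degree $1$ to linear functions on $\Lie T$, degree $d_\beta$
to $Q^\beta$, and degree $0$ to $q$ and $s$. The moduli spaces in
\eqref{ZGW} and \eqref{ZPT} have virtual dimension $d_\beta$. So both
series are sums of components of degrees $m=0,1,2,\dots$, and the
component of degree $m$ comes from the part of the integrand of complex
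degree $m$.

\begin{Theorem}\label{T1}
In every homogeneous component of $\ZPT$, the coefficient of $Q^\beta$
is the expansion of a rational function of $q^{1/2}$. After the
substitution $q^{1/2}=e^{s/2}$ in each component,
$$
\ZGW=\ZPT\,.
$$
\end{Theorem}

The component of degree $0$ is the usual GW/PT correspondence for toric
threefolds, see \cite{MNOP,MOOP,PP1}.

\subsubsection{}\label{s_rat}

Suppose the coefficient of $Q^\beta$ in $\ZPT$ is known to be a
rational function on a finite cover of $T\times\C^\times_q$, as it is
in \eqref{conPT}. Taking components and substituting $q=e^s$ both
commute with multiplication by its denominator. Theorem \ref{T1} then
says that the Gromov--Witten invariant of $Z$ of genus $g$ and class
$\beta$ is the term of total degree $2g-2$ in the expansion of this
function at the identity.

\subsection{Descendents}

\subsubsection{}

On the moduli of stable maps, $\tau_k(\gamma)$ stands for an additional
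marked point with the insertion $\psi^k\ev^*\gamma$. For a polynomial
$\Theta$ in the descendents we set
\begin{align*}
\lang\Theta\rang&=\sum_{\beta,g}Q^\beta(-1)^{(l_5,\beta)}s^{d_\beta}
\hbar^{g-1}\int_{[\Mb'_{g,r}(X,\beta)]^\vir}\Theta\,,\\
\lang\Theta\rang^\PT&=\sum_{\beta,n}Q^\beta(-1)^{n+(l_4,\beta)}
q^{n-d_\beta/2}\int_{[P_n(X,\beta)]^\vir}\Theta\,.
\end{align*}
In both brackets, $\beta=0$ contributes the constant term of $\Theta$.

\subsubsection{}

The following notation describes insertions that make sense on all
threefolds at once. Let $\kk=\Q(\ii)((s))$ and
$$
\bP=\kk[c_1,c_2,c_3,l][x_0,x_1,x_2,\dots]\,.
$$
Given $X,L_4,L_5$ and a polynomial $\gamma$ in $c_i$ and $l$, define
\begin{equation}\label{local}
[\gamma\,x_{k_1}\cdots x_{k_r}]=
\tau_{k_1}\cdots\tau_{k_r}(\Delta_*\gamma)
=\sum_{p\in X^T}\frac{\gamma|_p}{e_p}\,
\tau_{k_1}(p)\cdots\tau_{k_r}(p)\,,
\end{equation}
and extend this linearly to $\bP$. Here $\Delta:X\to X^r$ is the small
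diagonal, $\tau_k(p)$ is the descendent of the class of the point $p$,
and $e_p=c_3|_p$.

We also use variables $t_0,t_1,\dots$, which are evaluated at classes
in the localized cohomology of $X$ and may enter $\gamma$. For example,
$[t_kx_k]=\tau_k(t_k)$. We assign the weights
$$
\operatorname{wt}c_i=i\,,\quad\operatorname{wt}l=1\,,\quad
\operatorname{wt}x_k=k+2\,,\quad\operatorname{wt}t_k=1-k\,,
$$
and say that a monomial of weight $m+3$ has \emph{degree} $m$. If
$f\in\bP$ has degree $m$, then inserting $[f]$ raises the degree of
either bracket by $m$. Each graded piece of $\bP$ is finite-dimensional
over $\kk$.

\subsubsection{}

We use the following theorem of Pandharipande and Pixton. It is proven
in \cite{PP1} and the papers cited there, and is restated in the
introduction to \cite{PP2}. For toric $X$, the coefficient of $Q^\beta$
in $\lang\Theta\rang^\PT$ is rational in $q^{1/2}$. Moreover, there is
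a universal series $\bK$ in the variables $t_k$, with coefficients in
$\bP$, such that
\begin{equation}\label{PP}
\Big\langle\exp\sum_k\tau_k(t_k)\Big\rangle^\PT=\lang\exp\,[\bK]\rang
\qquad\text{for }q=e^s\,.
\end{equation}
Every term of $\bK$ has degree $0$ and contains at least one $t_k$ and
at least one $x_k$.

To compare with \cite{PP1,PP2}, replace their $q$ by $-q$, put
$s=\ii u$, and set
$$
\bK=\sum_{\alpha,\hat\alpha}
\frac{\widetilde\bK_{\alpha,\hat\alpha}}{|\Aut\alpha|}
\prod_it_{\alpha_i-1}\prod_jx_{\hat\alpha_j-1}\,.
$$
The sum is over pairs of nonempty partitions. The exponential in
\eqref{PP} is their sum over set partitions. The entry
$\widetilde\bK_{\alpha,\hat\alpha}$ is a polynomial in $c_1,c_2,c_3$ of
weight $|\alpha|-2\ell(\alpha)+3-|\hat\alpha|-\ell(\hat\alpha)$, which
is the statement about the degree. We need nothing else about $\bK$.

\section{Reduction to descendents}\label{s_red}

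\subsection{}

A \emph{local insertion} is a formal sum $D=\sum_{m\ge1}D_m$, where
$D_m\in\bP$ has degree $m$ and vanishes at $x=0$. We will show that
both partition functions have the form $\lang\exp[D]\rang$.

For $G\in\bP$, let $[G]^\partial$ be the differential operator obtained
from $[G]$ by replacing each $\tau_k(\gamma)$ with the derivative with
respect to $t_k$ in the direction $\gamma$.

\begin{Lemma}\label{wick}
Let $G$ be a local insertion. Let $F$ be a formal sum of monomials in
$t,x,c_i,l$ of nonnegative degree, with coefficients in $\kk$, in which
the terms independent of $t$ have positive degree. Then there is a
local insertion $D$, independent of $X,L_4,L_5$, such that
$$
\exp\big([G]^\partial\big)\exp\,[F]\,\Big|_{t=0}=
\mathrm{const}\cdot\exp\,[D]\,.
$$
The constant involves no descendents.
\end{Lemma}

\begin{proof}
Use the restrictions $t_k|_p$ as coordinates. Then $\tau_k(p)$ becomes
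$e_p\,\partial/\partial(t_k|_p)$, and by \eqref{local} the left side is
a product over $p\in X^T$. By Wick's formula, the logarithm of the
factor at $p$ is a sum over connected bipartite graphs. The vertices
are monomials of $G$ and of $F$, and an edge pairs a factor $x_k$ in
the former with a factor $t_k$ in the latter.

Each vertex contributes $e_p^{-1}$ and each edge contributes $e_p$. A
graph with first Betti number $b$ therefore contributes $e_p^{-1}$
times a universal monomial containing the factor $c_3^{\,b}$. Summing
over $p$, we get an expression of the form \eqref{local}. Since $t_kx_k$
and $c_3$ both have weight $3$, the degree of this monomial is the sum
of the degrees of the vertices. In particular, it is positive.

A graph of degree $m$ has at most $m$ vertices from $G$, each chosen
from a finite list. These determine the factors $t_k$ available to the
other vertices, and there are finitely many monomials of degree at most
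$m$ with given factors $t_k$. So each degree receives finitely many
contributions. The terms independent of $x$ form the constant.
\end{proof}

\subsection{}

We begin with stable pairs. Put $\mathbf{x}=\sum x_k$ and
$\mathbf{x}^\vee=\sum(-1)^kx_k$. Since $\ch_0\F=\ch_1\F=0$, formula
\eqref{Tvir} gives
$$
\ch T^\vir=\big[(\mathbf{x}+\mathbf{x}^\vee-\mathbf{x}\,\mathbf{x}^\vee)
\td(X)\big]\,.
$$
We also have $\ln\Ah=-\sum_{k\ge1}\frac{B_{2k}}{2k}\ch_{2k}$, where
$B_{2k}$ are the Bernoulli numbers. Hence the integrand in \eqref{ZPT}
is $\exp[G]$ for a universal local insertion $G$. Each of its
components is a polynomial in descendents, which proves the rationality
statement in Theorem \ref{T1}. By \eqref{PP},
$$
\ZPT=\lang\exp\,[G]\rang^\PT=
\Big\langle\exp\big([G]^\partial\big)\exp\,[\bK]\,\Big|_{t=0}\Big\rangle\,.
$$
Now apply Lemma \ref{wick}. The constant is $1$, as one sees by setting
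$Q=0$. We have obtained

\begin{Proposition}\label{pPT}
There is a local insertion $D^\PT$ such that
$\ZPT=\lang\exp\,[D^\PT]\rang$ for all $X,L_4,L_5$.
\end{Proposition}

\subsection{}

Next we turn to stable maps. Write $t(z)=\sum t_kz^k$. Up to a factor
independent of $Q$ and $t$, the total descendent potential of $X$ is
\begin{equation}\label{total}
\cD(t)=\exp\,[F_0]\,\Big\langle\exp\sum_k[t_kx_k]\Big\rangle\,.
\end{equation}
Here the factors $(-1)^{(l_5,\beta)}s^{d_\beta}$ are absorbed in the
Novikov variables, and
$$
F_0=\sum_{g\ge0,\;r\ge1}\frac{\hbar^{g-1}}{r!}\int_{\Mb_{g,r}}
e(\E^\vee\boxtimes TX)\,t(\psi_1)\cdots t(\psi_r)
$$
accounts for the constant maps. By a dimension count, all terms of
$F_0$ have degree $0$.

The quantum Riemann--Roch theorem \cite[Theorem 1]{CG} describes the
effect of inserting the class
$\exp\sum_{k\ge1}\mathsf{s}_k\ch_k(R\pi_*f^*L)$. Set
$$
a_j=\frac{B_{2j}}{(2j)!}\sum_{k\ge1}\mathsf{s}_k\ch_{k+1-2j}(L)\,,\qquad
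\mathsf{r}=\exp\Big(\frac12\sum_{k\ge1}\mathsf{s}_k\ch_k(L)\Big)\,,
$$
and consider the operators of multiplication by
$$
S(z)=\exp(a_0/z)\,,\qquad R(z)=\exp\sum_{j\ge1}a_jz^{2j-1}\,.
$$
Regard $\cD$ as a function of $\bq(z)=t(z)-z$. The theorem says that
the twisted potential at $t=0$ is, up to a factor independent of $Q$,
the value of $\widehat R\,\widehat S\,\cD$ at $\bq=-\mathsf{r}z$. Its
proof is a Riemann--Roch computation on the universal curve, and it
applies equally to integrals defined by localization. For the two line
bundles in \eqref{ZGW}, one adds the corresponding exponents.

\subsection{}

The quantized operators act by Givental's formulas \cite{Giv}:
$$
(\widehat R\,\cD)(\bq)=
\big(e^{\hbar\mathcal{V}(\partial,\partial)/2}\,\cD\big)(R^{-1}\bq)\,,
\qquad
(\widehat S\,\cD)(\bq)=
e^{\mathcal{W}(\bq,\bq)/2\hbar}\,\cD\big((S^{-1}\bq)_+\big)\,.
$$
The subscript $+$ discards the negative powers of $z$. Up to signs, the
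coefficients of the quadratic forms $\mathcal{V}$ and $\mathcal{W}$ are
those of
$$
\frac{R(z)R(z')-1}{z+z'}\qquad\text{and}\qquad
\frac{S(z)^{-1}S(z')^{-1}-1}{1/z+1/z'}\,.
$$
In our case they are operators of multiplication by universal
expressions in $c_1$ and $l$. It follows that
$$
\ZGW=\mathrm{const}\cdot\exp\big([G]^\partial\big)
\Big(\exp\,[W]\,\cD(t')\Big)\Big|_{t=0}\,.
$$
Here $G$ has a linear part, which effects the translation of $t$ by
$z(1-\mathsf{r}R^{-1})$, and a quadratic part, which comes from
$\mathcal{V}$. Further, $[W]=\mathcal{W}(\bq,\bq)/2\hbar$ and
$t'=z+(S^{-1}\bq)_+$.

Give $z$ the weight $1$. Then $t(z)$ has weight $1$, and all terms of
$R-1$, $S-1$, and $\mathsf{r}-1$ have positive weight. Hence all terms
of $G$, of $W$, and of $\sum(t'_k-t_k)x_k$ have positive degree. So
Lemma \ref{wick} applies to $G$ and
$$
F=W+F_0(t')+\sum_kt'_kx_k\,.
$$
The overall constant is again fixed by setting $Q=0$. This proves

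\begin{Proposition}\label{pGW}
There is a local insertion $D^\GW$ such that
$\ZGW=\lang\exp\,[D^\GW]\rang$ for all $X,L_4,L_5$.
\end{Proposition}

\subsection{}

Theorem \ref{T1} is now a consequence of the following statement, in
which no threefold appears.

\begin{Theorem}\label{T2}
$D^\PT=D^\GW$.
\end{Theorem}

\noindent
It will be proven in Section \ref{s_proof}.

\section{Descendents of the conifold}\label{s_con}

\subsection{}

In this section $X$ is the resolved conifold, with zero section $C$,
and $Z=X\times\C^2$. The tangent weights at the fixed points
$p_0,p_\infty$ are
$$
(w,a,b)\qquad\text{and}\qquad(-w,\,a+w,\,b+w)\,.
$$
The classes $c_1=w+a+b$ and $l$ are constants. We take $T$ of rank
four, so that $w,a,b,l$ are independent, and give these variables
complex values that are algebraically independent over $\Q$.

We call a series $\varphi\in\C[[Q]]$ \emph{tame} if $d\varphi/dQ$ is
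algebraic over $\C(Q)$. We call $f\in\bP$ tame if the coefficient of
every power of $s$ in $\lang[f]\rang/\lang1\rang$ is tame. The tame
elements of $\bP$ form a module over $\kk[c_1,l]$, and our goal is to
find its generators.

\subsection{}

Let $V$ be the two-dimensional equivariant cohomology of $X$, with its
Poincar\'e pairing. Note that
\begin{equation}\label{unit}
(1,1)=\frac{w+a+b}{ab(a+w)(b+w)}\ne0\,.
\end{equation}
Let $H$ be the divisor class that restricts to $0$ at $p_0$ and to $-w$
at $p_\infty$. The genus zero invariants of $X$ equal $1/d^3$, so
quantum multiplication by $H$ is
$$
H\star=\Xi_0+\frac{Q}{1-Q}\,\Xi_1\,,\qquad
\Xi_0\gamma=H\gamma\,,\quad\Xi_1\gamma=(a-H)(b-H)\int_C\gamma\,.
$$
The operators $\Xi_0,\Xi_1$ are self-adjoint. They do not commute,
since $\Xi_1(1)=0$ and $\Xi_1(H)\ne0$.

The two-point descendents of genus zero form the standard fundamental
solution $Y=Q^{H/z}(1+O(Q))\in\End(V)[[z^{-1}]]$ of the equation
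\begin{equation}\label{qde}
z\,dY=Y\Big(\Xi_0\,\frac{dQ}{Q}+\Xi_1\,\frac{dQ}{1-Q}\Big)\,,
\end{equation}
see \cite{Giv}. It satisfies $Y(-z)^*\,Y(z)=1$. Its value on the unit
is $Y\cdot1=Q^{H/z}J$, where
\begin{equation}\label{J}
J|_p=1+\sum_{k\ge0}z^{-k-2}\sum_{d>0}Q^d
\int_{[\Mb_{0,1}(X,d)]^\vir}\tau_k(p)\,.
\end{equation}

\subsection{}

\begin{Lemma}\label{alg}
For $g\ge1$ and any polynomial $P$ in the Hodge classes, the series
$\sum_{d>0}Q^d\int_{[\Mb_g(X,d)]^\vir}P$ is tame.
\end{Lemma}

\begin{proof}
Let $\Omega_{g,r}$ be the cohomological field theory of $X$. By the
divisor equation, $Q\frac{d}{dQ}$ of our series differs by a constant
from $\int_{\Mb_{g,1}}P\,\Omega_{g,1}(H)$. The theory is semisimple. By
the theorem of Givental and Teleman \cite{Giv,Tel}, the class
$\Omega_{g,1}(H)$ is a finite sum over graphs. Its coefficients are
polynomials in the entries of the matrix $\Psi$ of normalized
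idempotents, in the norms of the idempotents and their inverses, and in
the coefficients of a series $\mathsf{R}(z)=1+O(z)$ such that
$\Psi\,\mathsf{R}(z)\,e^{U/z}$ is a formal solution of the quantum
differential equation. Here $U$ is the diagonal matrix of canonical
coordinates. The idempotents are algebraic in $Q$, so it remains to
prove the same for $\mathsf{R}$.

With $\theta=zQ\frac{d}{dQ}$, equation \eqref{qde} is equivalent to the
Gauss equation
$$
\theta(\theta+w)\,\varphi=Q\,(\theta-a)(\theta-b)\,\varphi\,.
$$
The eigenvalues of $H\star$ are distinct. Hence a formal solution
$e^{u/z}\sum_{k\ge0}\varphi_kz^k$ with given $u$ and $\varphi_0\ne0$ is
unique up to a factor in $\C[[z]]$. Two such solutions are given by the
stationary phase expansions of Euler's integral
$$
\int\Big(y^{-b}(1-y)^{w+b}(1-Qy)^{a}\Big)^{1/z}\,\frac{dy}{y}\,.
$$
Its critical points are the two roots of
$$
Q(w+a)\,y^2+\big((b-a)Q-w\big)\,y-b=0\,.
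$$
They are nondegenerate for generic $Q$, and the values of
$Q\,du/dQ=-aQy/(1-Qy)$ at them are distinct. Each $\varphi_k$ is a
rational function of $Q$ and $y$ divided by the square root of the
Hessian, so it is algebraic. Thus the coefficients of $\mathsf{R}$ are
algebraic.
\end{proof}

\subsection{}

Genus zero descendents behave in the opposite way. The unitarity of $Y$
shows that $J$ takes values in the quadric
$$
\cQ=\Big\{\,j\in1+z^{-2}V[[z^{-1}]]\;:\;\big(j(z),j(-z)\big)=(1,1)\Big\}\,.
$$
The next proposition shows that there are no other relations, even
modulo tame series. Its proof is a version of the classical monodromy
argument for the independence of iterated integrals, cf.\ \cite{Chen}.

\begin{Proposition}\label{mono}
Let $\Phi$ be a polynomial in the coefficients of
$j\in1+z^{-2}V[[z^{-1}]]$. If $\Phi(J)$ is tame, then $\Phi$ is
constant on $\cQ$.
\end{Proposition}

\begin{proof}
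We work modulo a power of $z^{-1}$ large enough for $\Phi$ to be
defined. By \eqref{qde}, the coefficients of $Y$ are multivalued
analytic functions on $\C\setminus\{0,1\}$, and
$$
Y=1+\big(\Xi_0\ln Q-\Xi_1\ln(1-Q)\big)z^{-1}+\dots\,.
$$
Continuation along a loop takes $Y$ to $hY$, where $h$ is independent
of $Q$ and $h(-z)^*h(z)=1$. Let $\Gamma$ be the group of these elements
and let $\mathsf{G}$ be its Zariski closure. It is unipotent, hence
connected. Its elements have the form
$$
h=1+\big(\lambda(h)\,\Xi_0+\mu(h)\,\Xi_1\big)z^{-1}+\dots\,,
$$
where $\lambda,\mu:\mathsf{G}\to\C$ are homomorphisms. For
$h\in\Gamma$, the number $\lambda(h)$ is the increment of $\ln Q$.

\emph{The commutator subgroup $\mathsf{G}'$ acts transitively on
$\cQ$.} It preserves $\cQ$, since its elements are unitary and of the
form $1+O(z^{-2})$. The loops around $0$ and $1$ show that
$\Lie\mathsf{G}$ contains elements with leading terms $\Xi_0/z$ and
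$\Xi_1/z$. By \eqref{unit}, $V$ has an orthonormal basis whose first
vector is proportional to $1$. In this basis, $\Xi_0$ and $\Xi_1$ are
noncommuting symmetric $2\times2$ matrices. Their commutators of length
$k\ge2$ therefore span the antisymmetric matrices when $k$ is even, and
the traceless symmetric matrices when $k$ is odd. Applied to the vector
$1$, they give $1^\perp$ in the first case and all of $V$ in the
second.

Now let $j,j'\in\cQ$ and $j'-j=vz^{-k}+\dots$. If $k$ is even, the
equation of $\cQ$ gives $v\in1^\perp$. In either case, there is an
element of $\mathsf{G}'$ that takes $j$ to $j'+O(z^{-k-1})$.
Transitivity follows by induction on $k$.

\emph{The function $\Phi$ is constant on the $\mathsf{G}'$-orbit of
$J$.} For $h\in\mathsf{G}$, define a germ of a function of $Q$ at a
base point by
$$
\varphi_h=\Phi\Big(e^{-(\ln Q+\lambda(h))H/z}\;h\,Y\cdot1\Big)\,.
$$
The argument lies in $\cQ$, because $\Xi_1(1)=0$. We have
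$\varphi_1=\Phi(J)$, and continuation along a loop with monodromy $h'$
takes $\varphi_h$ to $\varphi_{hh'}$.

The map $h\mapsto d\varphi_h$ is a polynomial map from $\mathsf{G}$ to
a finite-dimensional vector space. Since $d\varphi_1$ is algebraic,
this map takes finitely many values on $\Gamma$. So it is constant on
$\mathsf{G}$, and $\kappa(h)=\varphi_h-\varphi_1$ is independent of
$Q$. Continuing this identity along a loop, we get
$$
\kappa(hh')=\kappa(h)+\kappa(h')
$$
for $h'\in\Gamma$, and then by density for all $h'\in\mathsf{G}$. Hence
$\kappa$ vanishes on $\mathsf{G}'$, that is,
$$
\Phi\big(Q^{-H/z}\,h\,Q^{H/z}\,J\big)=\Phi(J)\,,\qquad h\in\mathsf{G}'\,.
$$
The monodromy around $0$ is $e^{2\pi\ii H/z}$. So $Q^{H/z}$ lies in
$\mathsf{G}$ and normalizes $\mathsf{G}'$. This completes the proof.
\end{proof}

\subsection{}

We introduce coordinates on $1+z^{-2}V[[z^{-1}]]$ by writing
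$j|_p=1+\sum_ky^p_k\,z^{-k-2}$. Set
$$
\nu_k(y)=y_{2k}+\frac12\sum_{i+i'=2k-2}(-1)^iy_i\,y_{i'}\,,\qquad k\ge0\,.
$$
Then $\cQ$ is cut out by the equations
\begin{equation}\label{quadric}
\frac{\nu_k(y^{p_0})}{e_{p_0}}+\frac{\nu_k(y^{p_\infty})}{e_{p_\infty}}=0\,,
\qquad k\ge0\,.
\end{equation}

\begin{Lemma}\label{inv}
Let $f\in\Q(\ii)[c_1,c_2,c_3,l][y_0,y_1,\dots]$ vanish at $y=0$. If the
function
$$
\Phi_f=\sum_{p\in X^T}e_p^{-1}\,f|_p(y^p)
$$
is constant on $\cQ$, then $f=\sum_kA_k(c_1,l)\,\nu_k$ for some
polynomials $A_k$.
\end{Lemma}

\begin{proof}
The constant is $\Phi_f(1)=0$. The $\nu_k$ and the $y_k$ with odd $k$
freely generate the polynomial ring in $y$. By \eqref{quadric}, the
functions $\eta_k=\nu_k(y^{p_0})/e_{p_0}$, together with the
odd-numbered $y^p_k$ at both points, are free coordinates on $\cQ$.
Hence $f$ is a polynomial in the $\nu_k$ alone.

Let $f_I$ be the coefficient in $f$ of a monomial $\nu^I$ with
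$r\ge1$ factors. Regard $\phi=c_3^{\,r-1}f_I$ as a symmetric polynomial
in three Chern roots, depending on the parameter $l$. The coefficient
of $\eta^I$ in $\Phi_f$ gives
$$
\phi(w,a,b)=(-1)^{r-1}\,\phi(-w,\,a+w,\,b+w)\,.
$$
Since $w,a,b,l$ are algebraically independent, this is an identity of
polynomials. Let $\mathsf{e}_i$ be the coordinate vectors of $\C^3$. By
the symmetry of $\phi$, each of the three maps
$$
\epsilon\mapsto c_1\big(\mathsf{e}_1+\mathsf{e}_2+\mathsf{e}_3-
\mathsf{e}_i\big)-\epsilon\,,\qquad
c_1=\epsilon_1+\epsilon_2+\epsilon_3\,,
$$
multiplies $\phi$ by $(-1)^{r-1}$. These maps preserve $c_1$, and their
pairwise compositions are the translations by
$c_1(\mathsf{e}_i-\mathsf{e}_{i'})$. So $\phi$ is doubly periodic, hence
constant, on each plane $c_1=\mathrm{const}\ne0$. It is therefore a
polynomial in $c_1$ and $l$. Being divisible by $c_3^{\,r-1}$, it
vanishes unless $r=1$.
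\end{proof}

\subsection{}

The polynomials $\nu_k$ are the leading terms of tame insertions.
Define
$$
\omega_i=\sum_{g\ge1}\hbar^g\int_{\Mb_{g,1}}\psi^i\,
e(\E^\vee\boxtimes TX)=
\hbar\,\frac{\partial F_0}{\partial t_i}\bigg|_{t=0}\,.
$$
This is a polynomial in $c_1,c_2,c_3$ of weight $i+2$. For $k\ge0$, set
\begin{equation}\label{Mk}
M_k=x_{2k}+\sum_{i+i'=2k-2}(-1)^i
\Big(\frac\hbar2\,x_i\,x_{i'}+\omega_i\,x_{i'}\Big)\in\bP\,.
\end{equation}
It has degree $2k-1$.

We have $\lang[M_0]\rang=0$ by the string equation. For $k\ge1$,
Mumford's formula for stable maps \cite{FP} says that inserting
$\frac{(2k)!}{B_{2k}}\ch_{2k-1}\E$ in $\cD(0)$ gives the value at $t=0$
of
$$
\Big[x_{2k}+\frac\hbar2\sum_{i+i'=2k-2}(-1)^ix_i\,x_{i'}\Big]^\partial\,\cD\,.
$$
Substitute \eqref{total}. The terms in which all derivatives act on
$\exp[F_0]$ account for the constant maps. The remaining terms give
$$
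\frac{\lang[M_k]\rang}{\lang1\rang}=\frac{(2k)!}{B_{2k}}
\sum_{g\ge1}\hbar^{g-1}\sum_{d>0}Q^d
\int_{[\Mb_g(X,d)]^\vir}\ch_{2k-1}\E\,.
$$
By Lemma \ref{alg}, every $M_k$ is tame.

\begin{Proposition}\label{tame}
Let $\delta\in\bP$ be tame, of degree $m$, and zero at $x=0$. Then
$$
\delta=\sum_{k\ge0}A_k(c_1,l)\,M_k\,,
$$
where $A_k\in\kk[c_1,l]$ is homogeneous of weight $m+1-2k$.
\end{Proposition}

\begin{proof}
Use the variables $y_k=\hbar x_k$ and write
$\delta=s^Nf+O(s^{N+1})$, where $f$ is a polynomial in $y,c_i,l$ over
$\Q(\ii)$. A normalized bracket is a sum of products of connected
correlators, and each connected correlator is $O(\hbar^{-1})$. Hence,
by \eqref{J},
$$
\lang[\delta]\rang/\lang1\rang=s^N\,\Phi_f(J)+O(s^{N+1})\,.
$$
So $\Phi_f(J)$ is tame. By Proposition \ref{mono} and Lemma \ref{inv},
we have $f=\sum A'_k(c_1,l)\,\nu_k$. In the variables $y$ we also have
$\hbar M_k=\nu_k+O(s^2)$. Therefore
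$$
\delta-s^N\hbar\sum_kA'_k\,M_k
$$
satisfies the same hypotheses as $\delta$ and is $O(s^{N+1})$. We
repeat this step. The process converges $s$-adically, because only
finitely many monomials have degree $m$.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{s_proof}

\subsection{}

Suppose that $D^\PT$ and $D^\GW$ agree in degrees less than $m$, where
$m\ge1$, and put
$$
\delta=D^\PT_m-D^\GW_m\,.
$$
We have to show that $\delta=0$. By Propositions \ref{pPT} and
\ref{pGW}, for any $X,L_4,L_5$ the components of degree $m$ satisfy
\begin{equation}\label{diff}
(\ZPT-\ZGW)_m=\lang[\delta]\rang\,,\qquad
(\ln\ZPT-\ln\ZGW)_m=\frac{\lang[\delta]\rang}{\lang1\rang}\,.
\end{equation}

\subsection{}

First let $X$ be the conifold and $Z=X\times\C^2$. Then
$$
\ln\ZGW=\frac1{\epsilon_4\epsilon_5}\sum_{g\ge0}\sum_{d>0}Q^d
\int_{[\Mb_g(X,d)]^\vir}\Lambda(\epsilon_4)\Lambda(\epsilon_5)\,,
$$
while \eqref{conPT} can be written as
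$$
\ln\ZPT=\frac1{\epsilon_4\epsilon_5}\sum_{g\ge0}
\pi_g(\epsilon_4,\epsilon_5)\sum_{d>0}d^{2g-3}Q^d\,.
$$
Here $\pi_g$ is the part of $\Ah(\epsilon_4)\Ah(\epsilon_5)$ of total
degree $2g$.

The terms with $g=0$ in these two series are equal. The terms with
$g\ge1$ are tame: in the first series by Lemma \ref{alg}, and in the
second because their derivatives are rational. A given power of $s$ in
the component of degree $m$ comes from at most one value of $g$. So
$\delta$ is tame by \eqref{diff}, and Proposition \ref{tame} gives
\begin{equation}\label{delta}
\delta=\sum_{k\ge0}A_k(c_1,l)\,M_k\,.
\end{equation}

\subsection{}

To determine the $A_k$, let $X$ be the total space of
$N=N_a\oplus N_b$ over $C=\Pp$, and let $\beta$ be the class of $C$. We
denote the tangent weights at $p_0$ by $(w,a,b)$ and those at
$p_\infty$ by $(-w,a',b')$. The restrictions of
$l,\epsilon_4,\epsilon_5$ to $p_0$ are denoted by the same letters, and
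their restrictions to $p_\infty$ carry a prime.

For a polynomial $P$ in the Hodge classes with constant term $P_0$, set
$$
\bI(P)=P_0+\sum_{g\ge1}\hbar^g\int_{\Mb_{g,1}}P\,\Upsilon\,,\qquad
\Upsilon=\frac{\Lambda(w)\Lambda(a)\Lambda(b)}{w(w-\psi)}\,.
$$

\begin{Lemma}\label{degone}
For $\delta$ as in \eqref{delta}, the ratio of the coefficients of
$Q^{\beta}$ in $\lang[\delta]\rang$ and in $\lang1\rang$ is
$\rho(w,a,b,l)+\rho(-w,a',b',l')$, where
$$
\rho(w,a,b,l)=\sum_{k\ge0}A_k(w+a+b,\,l)\left(w^{2k-1}+
\frac{(2k)!}{B_{2k}}\,\frac{\bI(\ch_{2k-1}\E)}{\bI(1)}\right)
$$
and $\ch_{-1}=0$.
\end{Lemma}

\begin{proof}
A torus fixed map in the class $\beta$ consists of $C$ and, possibly,
contracted curves attached at $p_0$ and $p_\infty$. Its contribution is
the product of a factor from $C$ and a factor from each of the two
points \cite{GP}. In the absence of insertions, the total factor from
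$p_0$ is $\bI(1)$. With the insertion
$\prod_{i=1}^r\tau_{k_i}(p_0)$, it becomes
$$
(wab)^r\sum_{g\ge0}\hbar^g\int_{\Mb_{g,r+1}}\Upsilon\,
\psi_1^{k_1}\cdots\psi_r^{k_r}\,.
$$
The unstable integral with $g=0$ and $r=1$ is understood as
$(-w)^{k_1}/w$. By \eqref{local}, it suffices to show that the
insertion of $M_k/(wab)$ at $p_0$ gives
\begin{equation}\label{vertexM}
w^{2k-1}\,\bI(1)+\frac{(2k)!}{B_{2k}}\,\bI(\ch_{2k-1}\E)\,.
\end{equation}

For $k=0$ this is the string equation. For $k\ge1$ we use Mumford's
formula on $\Mb_{g,1}$ \cite{Mum,FP}:
$$
\frac{(2k)!}{B_{2k}}\ch_{2k-1}\E=\kappa_{2k-1}-\psi^{2k-1}+
\frac12\,\iota_*\sum_{i+i'=2k-2}(-1)^i\psi_\bullet^i\psi_\circ^{i'}\,.
$$
Here $\iota$ is the sum of the gluing maps, with the two branches at
the node ordered. We go through the terms of \eqref{Mk}.

The term $x_{2k}$ gives $w^{2k-1}$ in genus $0$ and the integral of
$\Upsilon\kappa_{2k-1}$ in positive genus. The quadratic term gives the
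contribution of the nonseparating node, since
$\Lambda(w)\Lambda(a)\Lambda(b)$ acquires the factor $wab$ on that
divisor. The terms $\omega_ix_{i'}$ in the stable range give the
contributions of the separating nodes. In the unstable case they give
$$
\sum_{i+i'=2k-2}\omega_i\,w^{i'-1}=\sum_{g\ge1}\hbar^g
\int_{\Mb_{g,1}}\Upsilon\,\big(w^{2k-1}-\psi^{2k-1}\big)\,.
$$
The sum of these four contributions is \eqref{vertexM}.
\end{proof}

\subsection{}

The stable pair series in the class $\beta$ is a special case of the
computation for reduced local curves in \cite{NO}. We include the short
derivation in our conventions. Put
$$
W_4=H^\bullet(C,qL_4)\,,\quad W_5=H^\bullet(C,q^{-1}L_5)\,,\quad
\cN=H^\bullet(C,N)+W_4+W_5\,.
$$

\begin{Lemma}\label{PTone}
The coefficient of $Q^\beta$ in $\ZPT$ is $\Ah(\cN)/e(\cN)$.
\end{Lemma}

\begin{proof}
The fixed points are $F=\cO_C(E)$ with $E=n_0p_0+n_\infty p_\infty$ and
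$n_0,n_\infty\ge0$. At such a point $n=1+n_0+n_\infty$ and
$$
T^\vir=H^\bullet(N)+H^0\big(\cO_E(E)\big)-
H^0\big(\cO_E\otimes\det N\big)\,.
$$
With $\sigma=s+l$, we have
$$
q^{n-d_\beta/2}\,e^{\tau_1(l)}=
\exp\Big(n_0\sigma+n_\infty\sigma'-\frac12\int_C\sigma\,c_1(N)\Big)\,.
$$
By the $q$-binomial theorem with base $e^{-w}$, the sum over $n_0$ is
$$
\sum_{n_0\ge0}(-e^\sigma)^{n_0}\prod_{j=0}^{n_0-1}
\frac{\sinh\frac12(a+b-jw)}{\sinh\frac12(j+1)w}=
\mathsf{S}^\bullet\left(\frac{e^{\epsilon_4}}{1-e^{-w}}+
\frac{e^{-\epsilon_5}}{1-e^{w}}\right),
$$
where $\mathsf{S}^\bullet$ is the plethystic exponential. Multiplying
this by the sum over $n_\infty$, we get
$$
\mathsf{S}^\bullet(W_4+W_5^\vee)=(-1)^{\rk W_4}\,
e^{\frac12c_1(W_5-W_4)}\,\frac{\Ah(W_4+W_5)}{e(W_4+W_5)}\,.
$$
By Riemann--Roch, $\rk W_4=1+(l_4,\beta)$ and
$c_1(W_5-W_4)=\int_C\sigma\,c_1(N)$. So the sign and the exponential
cancel the remaining factors in \eqref{ZPT}.
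\end{proof}

\subsection{}

On the other side, localization in $Z$ shows that the coefficient of
$Q^\beta$ in $\ZGW$ is $\bI_5\,\bI'_5/e(\cN)$. Here
$$
\bI_5=1+\sum_{g\ge1}\int_{\Mb_{g,1}}
\frac{\Lambda(w)\Lambda(a)\Lambda(b)\Lambda(\epsilon_4)\Lambda(\epsilon_5)}
{w(w-\psi)}\,,
$$
and $\bI'_5$ is the same expression in the weights at $p_\infty$. We
choose a family of examples in which both factors are classical. For
$n,n'\in\Z$, let
$$
N_a=\cO(n)\,,\quad N_b=\cO(-n-1)\,,\quad
L_4=\cO(n')\,,\quad L_5=\cO(-n'-1)\,,
$$
and specialize to $b=-a$. No weight of $\cN$ vanishes under this
specialization. We have
$$
a'=a-nw\,,\quad b'=w-a'\,,\quad l'=l-(n'+\tfrac12)w\,,
$$
and therefore
$$
w+\epsilon_4+\epsilon_5=0\,,\qquad
-w+a'+b'=0\,,\qquad\epsilon'_4+\epsilon'_5=0\,.
$$

The Mari\~no--Vafa formula \cite{LLZ,OP} for the one-box partition says
that
$$
1+\sum_{g\ge1}(-u^2)^g\int_{\Mb_{g,1}}
\frac{\Lambda(w)\Lambda(x)\Lambda(y)}{w(w-\psi)}=\Ah(u)
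\qquad\text{if }\,w+x+y=0\,.
$$
Together with \eqref{mumrel}, it gives $\bI_5=\Ah(a)$ and
$\bI'_5=\Ah(\epsilon'_4)$.

When $b=-a$, there are equivariant isomorphisms
$$
K_C\otimes N_b^{-1}=N_a(-p_0)\,,\qquad
K_C\otimes L_5^{-1}=L_4(-p_\infty)\,.
$$
Since $\Ah$ is even, Serre duality gives
$$
\Ah\big(H^\bullet(N)\big)=
\Ah\big(H^\bullet(N_a)-H^\bullet(N_a(-p_0))\big)=\Ah(a)\,.
$$
In the same way, $\Ah(W_4+W_5)=\Ah(\epsilon'_4)$. By Lemma \ref{PTone},
the coefficients of $Q^\beta$ in $\ZPT$ and $\ZGW$ agree for every
member of this family.

\subsection{}

By \eqref{diff} and Lemma \ref{degone}, it follows that
\begin{equation}\label{rho}
\rho(w,a,-a,l)=-\rho(-w,\,a',\,w-a',\,l')
\end{equation}
for all $n,n'\in\Z$. The coefficient of each power of $s$ in $\rho$ is
a polynomial in $a,b,l,w^{\pm1}$. Hence \eqref{rho} holds with $a'$ and
$l'$ as independent variables. In particular, its left side does not
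depend on $a$.

For $b=-a$, the term of genus $g$ in $\bI(P)$ is proportional to
$a^{2g}$ by \eqref{mumrel}. For $k\ge1$, the class $\ch_{2k-1}\E$
vanishes in genus $g<k$, and in genus $k$ it is a nonzero multiple of
$\lambda_k\lambda_{k-1}$. By \cite{P},
$$
\int_{\Mb_{k,1}}\frac{\lambda_k\lambda_{k-1}\,\Lambda(1)}{1-\psi}=
\frac{|B_{2k}|}{2k\,(2k)!}\ne0\,.
$$
So $\bI(\ch_{2k-1}\E)/\bI(1)$ vanishes at $a=0$ to order exactly $2k$.
If $k$ were the least positive index with $A_k\ne0$, the left side of
\eqref{rho} would have a nonzero coefficient of $a^{2k}$. Hence $A_k=0$
for all $k\ge1$.

Equation \eqref{rho} now reads $A_0(w,l)=A_0(0,l')$. Thus $A_0$ is a
constant. Since it is homogeneous of weight $m+1>0$, it is zero. We
conclude that $\delta=0$. This proves Theorem \ref{T2}, and with it
Theorem \ref{T1}. \qed

\section{Applications}\label{s_app}

\subsection{}

Let $X$ be a toric Calabi--Yau threefold and $Z=X\times\C^2$, so that
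$\epsilon_4,\epsilon_5$ are the weights of $\C^2$. The rigidity
conjecture of \cite{BS} predicts that the other equivariant parameters
drop out when the moduli of curves in $X$ are proper.

\begin{Corollary}\label{rigid}
Suppose that $P_n(X,\beta)$ is proper for all $n$. Then the coefficient
of $Q^\beta$ in $\ZGW(X\times\C^2)$ depends only on $\epsilon_4$ and
$\epsilon_5$.
\end{Corollary}

\begin{proof}
By the rigidity theorem of \cite{NO}, the integral of $\Ah(T^\vir)$
over $[P_n(X,\beta)]^\vir$ depends only on the constant
$c_1=-\epsilon_4-\epsilon_5$. Up to sign, the other factors in
\eqref{ZPT} combine into $(qe^l)^n$, and
$s+l=(\epsilon_4-\epsilon_5)/2$. Now apply Theorem \ref{T1}.
\end{proof}

Under the same hypothesis, $\ZPT$ is computed by the index vertex of
\cite{NO}. When the toric diagram has a preferred direction, this is
the refined vertex of \cite{IKV}, see \cite{NO,Arb}. By Section
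\ref{s_rat}, the refined vertex therefore computes the Gromov--Witten
invariants of $X\times\C^2$ in all genera.

\subsection{}

Put $q_1=e^{\epsilon_4}$ and $q_2=e^{\epsilon_5}$. For the conifold,
with an arbitrary Calabi--Yau torus action on $X\times\C^2$, we obtain
the multiple cover formula
$$
\sum_{g\ge0}\int_{[\Mb_g(X,d)]^\vir}
\frac{\Lambda(\epsilon_4)\Lambda(\epsilon_5)}{\epsilon_4\epsilon_5}=
\frac1{d\,\big(q_1^{d/2}-q_1^{-d/2}\big)\big(q_2^{d/2}-q_2^{-d/2}\big)}\,.
$$
It was proven for one special action in \cite{BS}. In the notation of
\cite{CNO}, it says that $\ZGW=1/(Q\sqrt{q_1q_2})_{q_1,q_2}$.

For local $\Pp\times\Pp$, and for the fibrations of $A_{r-1}$ surfaces
over $\Pp$, the refined vertex sum was identified in \cite{IKV,Taki}
with the five dimensional instanton partition function of pure $SU(r)$
gauge theory, multiplied by a perturbative factor. Whenever the
properness hypothesis holds, this partition function is therefore the
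Gromov--Witten partition function of $X\times\C^2$, for arbitrary
$q_1,q_2$. This is the equality tested in \cite{HS}.

\subsection{}

The del Pezzo surfaces that engineer the exceptional five dimensional
fixed points \cite{MS} are not all toric. They are covered by the
following extension.

\begin{Corollary}
Let $S$ be a smooth projective rational surface, and let $N,L_4,L_5$ be
line bundles on $S$ with $N\otimes L_4\otimes L_5=K_S$. Let $X$ be the
total space of $N$, with $T=\C^\times$ scaling its fibers, and
linearize $L_4,L_5$ so that $L_4\otimes L_5=K_X$. Then the conclusions
of Theorem \ref{T1} hold for $X,L_4,L_5$.
\end{Corollary}

\begin{proof}
The surface $S$ is an iterated blowup of $\Pt$ or of a Hirzebruch
surface. By moving the centers of the blowups, we deform it to a toric
surface, and the line bundles deform with it. The $T$-fixed loci in all
moduli spaces are proper in such a family, so both series are
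deformation invariant. We may thus assume that $S$ is toric.

Apply Theorem \ref{T1} to the full torus. Since the $T$-fixed loci are
proper, all coefficients of both series are regular at the generic
point of $\Lie T$. We restrict to $\Lie T$ one hyperplane at a time. At
each step, we scale the denominator of the rational function of $q$ so
that its coefficients are regular along the hyperplane and do not all
vanish there. The identities obtained by clearing this denominator then
restrict to the hyperplane.
\end{proof}

\subsection{}

Information also flows from maps to sheaves. For local $\Pt$, it is
proven in \cite{BS} that the Gromov--Witten free energies of
$X\times\C^2$ are quasimodular for $\Gamma_1(3)$ and satisfy the
extended holomorphic anomaly equations. By Theorem \ref{T1} and
Corollary \ref{rigid}, the same holds for the free energies of the
refined stable pair theory of local $\Pt$, as predicted in \cite{HK}.

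Further, $\ZGW$ depends only on $Z$ and not on the choice of the
subgroup $\C^\times_q$. Suppose a toric fivefold is presented in two
ways as $L_4\oplus L_5\to X$, and that both stable pair series are
rational in the sense of Section \ref{s_rat}. Then the two rational
functions have the same expansion at the identity, so they are equal.
This is a duality between threefolds of the kind predicted in
\cite{NO}.

\subsection{}

Finally, Theorem \ref{T2} is universal, and it can be applied beyond
toric geometry. The graph expansion in Lemma \ref{wick} is valid for
any smooth projective threefold. The contractions along a spanning tree
merge the small diagonals into one, and each further edge contributes
$\Delta^*\Delta_*1=c_3$. The same local insertions $D^\PT$ and $D^\GW$
result. Hence \eqref{intro}, with $T$ trivial, holds for every smooth
projective threefold that satisfies the descendent correspondence
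\eqref{PP} for all cohomology classes, including the odd ones. That
correspondence is conjectured in general in \cite{PP1,PP2}.

\end{document}
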